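\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cla}[thm]{Claim}
\numberwithin{equation}{section}
\def\supp{\operatorname{supp}}
\def\Lip{\operatorname{Lip}}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\RR{\mathcal{R}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\def\M{\mathfrak{m}}

\begin{document}

\title[A virial inequality for the Riesz transform]
{A virial inequality for the Riesz transform:\\
Wolff energies and reflectionless measures in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $K(x)=\tfrac{x}{|x|^{s+1}}$ be the kernel of the $s$-Riesz transform in $\R^d$, where $s\in(0,d)$. This paper is about lower bounds for $K*\mu$ on the support of a positive measure $\mu$. For general measures, the literature has two sources of such bounds. One is the positivity of the symmetrized kernel (Menger curvature), which is lost when $s>1$ \cite{Far}. The other is a maximum principle, which is available for $s\geq d-1$ and conjectural for $1<s<d-1$ \cite{EN}.

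We prove a weighted virial inequality that holds for every $s>2$ and does not depend on $d$. It has two applications, one to the Wolff energy and one to reflectionless measures. Neither places any restriction on the codimension $d-s$, and neither needs a lower density bound.

\subsection{The Wolff energy}
For a finite measure $\mu$ and a cube $Q$ in the dyadic lattice $\D$, put
$$w_\mu(Q)=\Bigl(\frac{\mu(3Q)}{\ell(Q)^s}\Bigr)^2\mu(3Q),\qquad \RR_\eps\mu(x)=\int_{|x-y|>\eps}K(x-y)\,d\mu(y).$$
The sum of the numbers $w_\mu(Q)$ is comparable to the Wolff energy
$$\mathcal{W}(\mu)=\int_{\R^d}\int_0^\infty\Bigl(\frac{\mu(B(x,r))}{r^s}\Bigr)^2\frac{dr}{r}\,d\mu(x).$$
For $s\in(0,1)$, the work of Mateu, Prat and Verdera \cite{MPV} gives
\begin{equation}\label{MPV}
\sum_{Q\in\D}w_\mu(Q)\leq C\sup_{\eps>0}\int_{\R^d}|\RR_\eps\mu|^2d\mu
\end{equation}
for non-atomic $\mu$. The Mateu--Prat--Verdera conjecture says that, for every non-integer $s$, boundedness of the Riesz transform in $L^2(\mu)$ forces $\mathcal{W}(\chi_Q\mu)\leq C\mu(Q)$ for all cubes $Q$. It would follow at once from (\ref{MPV}). The conjecture was proved for $s\in(d-1,d)$ by Jaye, Nazarov, Reguera and Tolsa \cite{JNRT}, after the partial results of \cite{ENV,JN,RT}. Its counterpart for integer $s$ and Ahlfors--David regular measures is the David--Semmes problem. That problem was solved in codimension one by Nazarov, Tolsa and Volberg \cite{NTV}, and in the remaining codimensions in the recent preprint \cite{OAI}.

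Our first theorem is that (\ref{MPV}) holds in every codimension once the $\ell^1$ norm on its left hand side is replaced by an $\ell^q$ norm. The threshold for $q$ is independent of $d$ and tends to $2$ as $s\to\infty$. We say that $\mu$ has \emph{finite energy} if $\iint|x-y|^{1-s}d\mu(x)d\mu(y)<\infty$.

\begin{thm}\label{wolffthm}
Let $s\in(3,d)$ and $q>\tfrac{2(s+1)}{s-3}$. There is $C=C(s,d,q)$ such that every finite measure $\mu$ of finite energy satisfies
$$\Bigl(\sum_{Q\in\D}w_\mu(Q)^q\Bigr)^{1/q}\leq C\liminf_{\eps\to0}\int_{\R^d}|\RR_\eps\mu|^2d\mu.$$
\end{thm}

No growth condition is imposed on $\mu$, and its total mass does not appear. Keeping only one term, we find that a bound for the Riesz transform of $\mu$ in $L^2(\mu)$ forces $\mu(B(x,r))\leq Cr^{2s/3}$ for every ball. The exponent $\tfrac{2s}{3}$ is dictated by scaling. For families of cubes of dimension less than $\tfrac{s-3}{4}$, the proof gives the conjectured exponent $q=1$ in weak form (Remark \ref{thin}).

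\subsection{Reflectionless measures}
A measure is reflectionless if its Riesz transform is constant on its support, in the weak sense recalled in Section \ref{refl}. Jaye and Nazarov \cite{JN} reduced both the David--Semmes problem and a weak form of the Mateu--Prat--Verdera conjecture to describing the reflectionless measures that are \emph{nice}, meaning that
\begin{equation}\label{growth}
\mu(B(x,r))\leq\Lambda r^s\quad\text{for some $\Lambda$ and all }x\in\R^d,\ r>0.
\end{equation}
The only such measure is zero if $s\in(0,1)$ \cite{PT} or $s\in(d-1,d)$ \cite{JN}. For integer $s$ the expected answer is that they are flat. See Tolsa's survey \cite{Tol}, and \cite{CLL} for flatness under additional hypotheses, one of which is a lower bound for the mass of large balls.

For arbitrary $s$, it is shown in \cite{JN} that a non-zero reflectionless measure has infinite energy. This corresponds to growth of order $R^{s/2}$. The question that closes Section 10 of \cite{JN} asks whether, for $s\in(1,d-1)$, a non-zero nice reflectionless measure must satisfy $\mu(B(0,R))\geq R^{s/2+\eps}$ for some $\eps>0$ and all large $R$. We pass the exponent $\tfrac s2$ for every $s>2$, with the mass of the ball replaced by its Poisson regularization
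$$\M_\mu(R)=\int_{\R^d}\Bigl(1+\frac{|x|}{R}\Bigr)^{-s-1}d\mu(x).$$

\begin{thm}\label{growththm}
Let $s\in(2,d)$, and let $\mu$ be a non-zero nice reflectionless measure for the $s$-Riesz transform. If
$$b<\min\Bigl(s-1,\ \frac{3s-1}{4}\Bigr),$$
then $\M_\mu(R)\geq R^b$ for all sufficiently large $R$. Moreover, for all sufficiently large $R$ there is $r\in[R,R^s]$ with $\mu(B(0,r))\geq r^b$.
\end{thm}

A measure with finite Wolff energy satisfies $\mu(B(0,R))\leq CR^{2s/3}$. Since $\tfrac{3s-1}{4}>\tfrac{2s}{3}$ for $s>3$, we obtain the following Liouville theorem.

\begin{cor}
If $s\in(3,d)$, then the only nice reflectionless measure with $\mathcal{W}(\mu)<\infty$ is the zero measure.
\end{cor}

These results fall short of the Mateu--Prat--Verdera conjecture, which needs $q=1$, and they do not classify reflectionless measures. Also, Theorem \ref{growththm} does not cover $s\in(1,2]$, and it bounds the unsmoothed mass only along a sequence of radii.

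\subsection{The virial inequality}
The proof of the infinite energy result in \cite{JN} pairs the Riesz transform with the vector field $x$. After symmetrization, the integrand is positive. The same is true of the field $x/|x|^j$ for $j\leq1$, and for no larger $j$. Each unit of decay beyond $j=1$ is worth half a power of $R$ in Theorem \ref{growththm}, while Theorem \ref{wolffthm} needs $j>1+\tfrac s3$.

We show that, for $s\geq3$, \emph{the pairing stays non-negative on positive measures all the way up to $j=\tfrac{s+1}{2}$}. The proof places a positive definite kernel below the integrand, and so uses the sign of the measure together with positive definiteness. This device is familiar from linear programming bounds for packings \cite{CE}. The use of power weights and logarithmic coordinates has a precedent in Maz'ya's weighted positivity for higher order elliptic operators \cite{Maz}. Appendix \ref{sharp} shows that the range of $j$ is asymptotically optimal as $s\to\infty$, among ranges that are independent of $d$.

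\section{Preliminaries}

\subsection{General notation}
\begin{itemize}
\item Measures are non-negative and locally finite, and balls are open. Unless stated otherwise, $c$ and $C$ are positive constants depending on $s$, $d$ and the exponents that have been fixed.
\item We assume that $s>2$, and set
$$p=\frac{s-1}{2},\qquad \kappa=\min\Bigl(s-1,\frac{s+1}{2}\Bigr),\qquad \langle x\rangle=\sqrt{1+|x|^2}.$$
\item The energy of $\mu$ in a set $A$ is $\E_\mu(A)=\iint_{A\times A}|x-y|^{1-s}d\mu(x)d\mu(y)$. If $\mu$ satisfies (\ref{growth}), then $\int_{B(x,r)}|x-y|^{1-s}d\mu(y)\leq C\Lambda r$, so bounded sets have finite energy.
\item Dyadic cubes are half-open. The centre of $Q$ is $x_Q$, and $Q^{(k)}$ is its ancestor of sidelength $2^k\ell(Q)$.
\item $\Lip_0(U)$ consists of the Lipschitz vector fields with compact support in $U$.
\end{itemize}

\subsection{The Riesz transform as a functional}\label{functional}
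For a Lipschitz vector field $v$ and a finite measure $\mu$ of finite energy, set
$$\Gamma_v(x,y)=(v(x)-v(y))\cdot K(x-y),\qquad \langle\RR\mu,v\rangle=\frac12\iint\Gamma_v\,d\mu\,d\mu.$$
The integral converges absolutely, because $|\Gamma_v(x,y)|\leq\|v\|_{\Lip}|x-y|^{1-s}$. If $v$ is also bounded, then antisymmetry and dominated convergence give
$$\langle\RR\mu,v\rangle=\lim_{\eps\to0}\int\RR_\eps\mu\cdot v\,d\mu.$$

\subsection{Reflectionless measures}\label{refl}
Let $\mu$ be a nice measure. For $R>0$, write $\mu_R=\chi_{B(0,8R)}\mu$ and
$$H_R(x)=\int_{|y|\geq8R}[K(x-y)-K(-y)]\,d\mu(y),\qquad x\in B(0,4R).$$
In \cite{JN}, $\mu$ is called \emph{reflectionless} if the Riesz transform of $f\mu$ has zero pairing with the constant function $1$ whenever $f$ is Lipschitz, compactly supported and of $\mu$-mean zero. Split that pairing at the sphere $|y|=8R$, and let $f$ run over the components of a vector field. The condition then reads
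$$\langle\RR\mu_R,v\rangle+\int H_R\cdot v\,d\mu=0$$
for all $R>0$ and all $v\in\Lip_0(B(0,4R))$ with $\int v\,d\mu=0$.

A linear functional that vanishes on the fields of mean zero has the form $v\mapsto h\cdot\int v\,d\mu$ for some $h\in\R^d$. Taking $H=h-H_R$, we obtain for each $R$ a vector field $H$ on $B(0,4R)$ such that
\begin{equation}\label{equil}
\langle\RR\mu_R,v\rangle=\int H\cdot v\,d\mu\quad\text{for all }v\in\Lip_0(B(0,4R)),
\end{equation}
and
\begin{equation}\label{Hlip}
\|H\|_{\Lip}\leq C\int_{|y|\geq 8R}\frac{d\mu(y)}{|y|^{s+1}}\leq C\frac{\M_\mu(R)}{R^{s+1}}.
\end{equation}
This is all that we use of the reflectionless property.

\subsection{Positive definite functions}\label{pd}
Products of positive definite kernels are positive definite. A bounded continuous positive definite kernel has non-negative integral against $\nu\times\nu$ for each finite measure $\nu$. Our examples come from Euler's beta integral,
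\begin{equation}\label{beta}
\int_{\R}\frac{e^{2zt}}{\cosh^{2a}t}\,dt=2^{2a-1}\frac{\Gamma(a+z)\Gamma(a-z)}{\Gamma(2a)},\qquad|\operatorname{Re}z|<a.
\end{equation}
For imaginary $z$, it shows that $\cosh^{-\alpha}t$ has positive Fourier transform for every $\alpha>0$. Hence
\begin{equation}\label{halpha}
h_\alpha(t)=-\frac1\alpha\frac{d^2}{dt^2}\cosh^{-\alpha}t=\frac{1-\alpha\sinh^2t}{\cosh^{\alpha+2}t}
\end{equation}
is positive definite. So is
\begin{equation}\label{sinhratio}
\frac{\sinh jt}{\sinh\kappa t}=\frac j\kappa\prod_{n\geq1}\frac{\pi^2n^2+j^2t^2}{\pi^2n^2+\kappa^2t^2},\qquad0\leq j\leq\kappa,
\end{equation}
since each factor in the product is a convex combination of $1$ and a function of the form $(1+ct^2)^{-1}$.

\section{Main Results}

Both theorems rest on the following inequality. For $j=0$ it is the identity used in \cite{JN}.

\begin{prop}\label{virial}
Let $0\leq j\leq\kappa$ and $v(x)=x/\langle x\rangle^j$. Every finite measure $\mu$ of finite energy satisfies
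$$2\langle\RR\mu,v\rangle\geq\Bigl(1-\frac j\kappa\Bigr)\iint\frac{d\mu(x)\,d\mu(y)}{\max(\langle x\rangle,\langle y\rangle)^{j}\,|x-y|^{s-1}}.$$
\end{prop}

For a reflectionless measure, this inequality forces the \emph{energy} to grow. To deduce that the mass grows, we must know that the energy does not concentrate at small scales. That is the content of the second proposition.

\begin{prop}\label{noconc}
Let $\mu$ be a non-zero nice reflectionless measure. There is a constant $C=C(s,d,\mu)$ such that, for all sufficiently large $R$,
\begin{equation}\label{noconc1}
\E_\mu(B(0,R))\leq C(\log R)^{s+1}\frac{\M_\mu(R)^2}{R^{s-1}},
\end{equation}
and the field $H$ in (\ref{equil}) satisfies
\begin{equation}\label{noconc2}
\sup_{B(0,4R)}|H|\leq C(\log R)^{s+2}\frac{\M_\mu(R)}{R^s}.
\end{equation}
\end{prop}

Proposition \ref{virial} is proved in Sections \ref{outline} and \ref{minorants}, and Theorem \ref{wolffthm} is deduced from it in Section \ref{senior}. Proposition \ref{noconc} is proved in Section \ref{concsec}, and Theorem \ref{growththm} in Section \ref{infinity}.

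\section{The proof of Proposition \ref{virial}: reduction to one variable}\label{outline}

For $\lambda\geq1$ and $t\in\R$, define
$$f_{j,\lambda}(t)=\frac{\cosh jt-\lambda\sinh jt\,\tanh t}{\cosh^{2p\lambda}t}.$$

\begin{lem}\label{minorant}
For every $\lambda\geq1$ there is a continuous, real valued, positive definite function $h$ on $\R$ such that $f_{\kappa,\lambda}\geq h$ everywhere.
\end{lem}

We postpone the proof to the next section, and show now that the lemma implies Proposition \ref{virial}.

For $x,y\in\R^d$, let $X=(x,1)$ and $Y=(y,1)$, so that $|X|=\langle x\rangle$. Set
$$t=\frac12\log\frac{|X|}{|Y|},\qquad\omega=\frac12\Bigl(1+\frac{X\cdot Y}{|X||Y|}\Bigr),\qquad\delta=\cosh^2t-\omega.$$
The kernel $\omega$ is positive definite \emph{and} takes values in $[0,1]$. Both properties will be needed. We have
$$|x-y|^2=4|X||Y|\,\delta,\qquad|x|^2-|y|^2=4|X||Y|\sinh t\cosh t,$$
and
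$$(v(x)-v(y))\cdot(x-y)=\frac{|X|^{-j}+|Y|^{-j}}{2}|x-y|^2+\frac{|X|^{-j}-|Y|^{-j}}{2}(|x|^2-|y|^2).$$
Since $s+1=2p+2$, it follows that
\begin{equation}\label{cylinder}
\Gamma_v(x,y)=\frac{k_j(t,\omega)}{4^p(|X||Y|)^{p+j/2}},\qquad k_j=\frac{\cosh jt}{\delta^{p}}-\frac{\sinh jt\,\sinh t\,\cosh t}{\delta^{p+1}}.
\end{equation}
We compare $k_j$ with the endpoint kernel $k_\kappa$ through the identity
\begin{equation}\label{split}
k_j=\frac{\sinh(\kappa-j)t}{\sinh\kappa t}\,\delta^{-p}+\frac{\sinh jt}{\sinh\kappa t}\,k_\kappa.
\end{equation}
By the concavity of $u\mapsto1-e^{-u}$,
$$\frac{\sinh(\kappa-j)t}{\sinh\kappa t}=e^{-j|t|}\,\frac{1-e^{-2(\kappa-j)|t|}}{1-e^{-2\kappa|t|}}\geq\Bigl(1-\frac j\kappa\Bigr)e^{-j|t|}.$$
As $(|X||Y|)^{1/2}e^{|t|}=\max(|X|,|Y|)$, the first term of (\ref{split}) contributes at least the right hand side of the inequality in Proposition \ref{virial}. It remains to check that
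\begin{equation}\label{remains}
\iint\frac{\sinh jt}{\sinh\kappa t}\,k_\kappa(t,\omega)\,d\nu(x)d\nu(y)\geq0,\qquad d\nu(x)=\frac{d\mu(x)}{|X|^{p+j/2}}.
\end{equation}

Let $c_m=p(p+1)\cdots(p+m-1)/m!$, with $c_0=1$. Off the diagonal, which is a null set for $\nu\times\nu$, the binomial series gives
$$\delta^{-p}=\sum_{m\geq0}\frac{c_m\omega^m}{\cosh^{2p+2m}t},\qquad\delta^{-p-1}=\sum_{m\geq0}\Bigl(1+\frac mp\Bigr)\frac{c_m\omega^m}{\cosh^{2p+2m+2}t}.$$
Therefore
$$k_\kappa(t,\omega)=\sum_{m\geq0}c_m\,\omega^mf_{\kappa,1+m/p}(t).$$
We may integrate this series term by term in (\ref{remains}). Indeed, $\delta\geq\sinh^2t$ and $|\tanh\kappa t|\leq\kappa|\tanh t|$, so the sum of the absolute values of its terms is at most $(1+\kappa)\delta^{-p}\cosh\kappa t$. After multiplication by $\tfrac{\sinh jt}{\sinh\kappa t}(|X||Y|)^{-p-j/2}$, this is at most
$$C(|X|^{-j}+|Y|^{-j})|x-y|^{1-s}\leq C|x-y|^{1-s},$$
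which is integrable with respect to $\mu\times\mu$.

Finally, fix $m$, and let $h$ be given by Lemma \ref{minorant} for $\lambda=1+\tfrac mp$. Then
$$\iint\frac{\sinh jt}{\sinh\kappa t}\,\omega^mf_{\kappa,\lambda}(t)\,d\nu\,d\nu\geq\iint\frac{\sinh jt}{\sinh\kappa t}\,\omega^mh(t)\,d\nu\,d\nu\geq0.$$
The first inequality holds because $\nu$ and the first two factors are non-negative. The second holds because all three factors are bounded positive definite kernels, by (\ref{sinhratio}) and the fact that $t=\tfrac12\log|X|-\tfrac12\log|Y|$. This proves (\ref{remains}), and hence the proposition.

\section{Positive definite minorants}\label{minorants}

In this section we prove Lemma \ref{minorant}. If $\lambda=1$, then $f_{\kappa,\lambda}>0$ and we take $h=0$. From now on $\lambda>1$, and $f=f_{\kappa,\lambda}$.

\subsection{The case $s<3$}
Here $\kappa=2p<2$, and $f$ is itself positive definite. To see this, put $a=p\lambda>p$ and note that
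$$f(t)=\frac{1}{2p}\frac{d}{dt}\,\frac{\sinh2pt}{\cosh^{2a}t}.$$
Integration by parts and (\ref{beta}) show that, for $\xi>0$, the integral $\int f(t)\cos(2\xi t)\,dt$ is a positive multiple of the imaginary part of $\Gamma(a+p+i\xi)\Gamma(a-p-i\xi)$. By the product formula for $\Gamma$, this number has argument
$$\sum_{n\geq0}\Bigl(\arctan\frac{\xi}{a-p+n}-\arctan\frac{\xi}{a+p+n}\Bigr).$$
The sum is positive. Since $2p<2$, it is at most $\arctan\tfrac{\xi}{a-p}+\arctan\tfrac{\xi}{a-p+1}<\pi$. So the even function $f$ has non-negative Fourier transform.

\subsection{The case $s\geq3$}
Now $p\geq1$ and $\kappa=p+1$. We shall see that $f$ has exactly one positive zero. The minorant will be a multiple of the function $h_\alpha$ from (\ref{halpha}) that has the same zero. We need two elementary facts.

\begin{cla}\label{concave}
For $t\geq0$, the quantity
$$G=\frac{\sinh\kappa t\,\sinh t}{\cosh pt}=\sinh^2t+\frac12\sinh2t\,\tanh pt$$
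is a strictly increasing concave function of $\sigma=\sinh^2t$.
\end{cla}

\begin{proof}
Since $d\sigma/dt=\sinh2t$,
$$\frac{dG}{d\sigma}=1+\coth2t\,\tanh pt+\frac{p}{2\cosh^2pt}>0.$$
The derivative of this expression in $t$ is
$$\frac{p}{\cosh^2pt}\Bigl(\coth2t-\frac{\sinh2pt}{p\sinh^22t}-p\tanh pt\Bigr).$$
The bracket decreases in $p$, and at $p=1$ it equals $\coth2t-\tfrac1{\sinh2t}-\tanh t=0$.
\end{proof}

\begin{cla}\label{logcosh}
For all $t>0$ and $p\geq1$,
$$\log\cosh pt\leq\bigl(2p\coth t\,\coth((p+1)t)-\coth^2t\bigr)\log\cosh t.$$
\end{cla}

\begin{proof}
Fix $t$, and let $L=\log\cosh t$ and $\psi(y)=y\coth(y+t)-\log\cosh y$. The right hand side minus the left hand side is
\begin{equation}\label{difference}
(2L\coth t-t)\,p\coth((p+1)t)+\psi(pt)-L\coth^2t.
\end{equation}
This vanishes at $p=1$, because $2\coth t\coth2t-\coth^2t=1$. The concavity of $\tanh$ gives $L\geq\tfrac12t\tanh t$, so that $2L\coth t-t\geq0$. Also $p\coth((p+1)t)$ increases with $p$, since $\tfrac p{p+1}$ and $(p+1)\coth((p+1)t)$ both do. Thus (\ref{difference}) is non-negative provided that $\psi(y)\geq\psi(t)$ for $y\geq t$.

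To prove this, write $u=e^{-2t}$ and $e^{-2y}=\theta u$, where $\theta\in(0,1]$. Then
$$\psi(y)=\log2+\frac{2y\,\theta u^2}{1-\theta u^2}-\log(1+\theta u).$$
At $y=t$ the middle term is $a=\tfrac{2tu^2}{1-u^2}$. From $2tu\leq1-u$ we get $a\leq\tfrac u{1+u}<1$. Hence
$$2y=2t+\log\frac1\theta\geq2t+(1-\theta)a=2t\,\frac{1-\theta u^2}{1-u^2},$$
and so the middle term is at least $\theta a$ for every $y\geq t$. Consequently
$$\psi(y)-\psi(t)\geq\log\frac{1+u}{1+\theta u}-(1-\theta)a\geq(1-\theta)\Bigl(\frac u{1+u}-a\Bigr)\geq0,$$
as required.
\end{proof}

All the functions involved are even, so we consider only $t\geq0$. The identity $\cosh\kappa t\cosh t-\sinh\kappa t\sinh t=\cosh pt$ gives
$$f(t)=\frac{\cosh pt}{\cosh^{2p\lambda+1}t}\bigl(1-(\lambda-1)G(\sigma)\bigr).$$
As $G$ increases from $0$ to $\infty$, the function $f$ has a single positive zero $t_0$. Put $\sigma_0=\sinh^2t_0$ and $\alpha=1/\sigma_0$. Then
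\begin{equation}\label{zero}
\lambda=\coth t_0\coth\kappa t_0,\qquad\alpha+1=\coth^2t_0,
\end{equation}
and $f=AB\,h_\alpha$, where
$$A(t)=\cosh pt\,(\cosh t)^{\alpha+1-2p\lambda},\qquad B(t)=\frac{\sigma_0}{G(\sigma_0)}\cdot\frac{G(\sigma)-G(\sigma_0)}{\sigma-\sigma_0}.$$
We define $B(t_0)$ by continuity. By Claim \ref{concave}, $B$ is positive and non-increasing.

The function $A$ need not be monotone. However, $\log A$ is a concave function of $\log\cosh t$. Indeed, its derivative in that variable is $p\tanh pt/\tanh t$ plus a constant, and
$$\frac d{dt}\log\frac{\tanh pt}{\tanh t}=\frac{2p}{\sinh2pt}-\frac2{\sinh2t}\leq0.$$
By (\ref{zero}) and Claim \ref{logcosh}, $A(t_0)\leq1=A(0)$. Concavity now implies that $A\geq A(t_0)$ on $[0,t_0]$ and $A\leq A(t_0)$ on $[t_0,\infty)$. The product $AB$ has the same two properties. Since $h_\alpha\geq0$ on $[0,t_0]$ and $h_\alpha\leq0$ on $[t_0,\infty)$, we conclude that
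$$f\geq A(t_0)B(t_0)\,h_\alpha\quad\text{on }\R.$$
The right hand side is positive definite, and Lemma \ref{minorant} is proved.

\section{Senior cubes and the proof of Theorem \ref{wolffthm}}\label{senior}

Let $s>3$, so that $\kappa=\tfrac{s+1}2$. We may assume that the lower limit in the theorem is finite. By Section \ref{functional} and weak compactness, there is a function $f\geq0$ such that $\|f\|^2:=\int f^2d\mu$ does not exceed this lower limit, and
$$|\langle\RR\mu,v\rangle|\leq\int|v|f\,d\mu\quad\text{for all bounded Lipschitz }v.$$
Put $j_0=1+\tfrac s3$ and $r=\tfrac{3q}2$. For $Q\in\D$, set
$$e(Q)=\frac{\E_\mu(3Q)}{\ell(Q)^{j_0}},\qquad g(Q)=\frac1{\ell(Q)^{s/3}}\int_{3Q}f\,d\mu.$$
Since $\mu(3Q)^2\leq C\ell(Q)^{s-1}\E_\mu(3Q)$, we have
\begin{equation}\label{massenergy}
\mu(3Q)\leq Ce(Q)^{1/2}\ell(Q)^{2s/3},\qquad w_\mu(Q)\leq Ce(Q)^{3/2}.
\end{equation}
It therefore suffices to prove that $\sum_Qe(Q)^r\leq C\|f\|^{4r/3}$.

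The hypothesis on $q$ says exactly that $(\kappa-j_0)(r-1)>j_0$, where $\kappa-j_0=\tfrac{s-3}6$. Choose $\gamma$ and $j$ with
\begin{equation}\label{gamma}
\gamma(r-1)>j_0,\qquad j_0+\gamma<j<\kappa.
\end{equation}
After a translation and a dilation, Proposition \ref{virial} applies to the field $v(x)=(x-x_Q)\langle\tfrac{x-x_Q}{\ell(Q)}\rangle^{-j}$. We have $|v|\leq\ell(Q)$ everywhere, and $|v|\leq C2^{k(1-j)}\ell(Q)$ outside $3Q^{(k-1)}$. Hence
$$\E_\mu(3Q)\leq C\ell(Q)\sum_{k\geq0}2^{k(1-j)}\int_{3Q^{(k)}}f\,d\mu,$$
and so
\begin{equation}\label{ancestor}
e(Q)\leq C\sum_{k\geq0}2^{-k(j-j_0)}g(Q^{(k)})\leq C\max_{k\geq0}2^{-\gamma k}g(Q^{(k)}).
\end{equation}
The maximum exists because $f\in L^1(\mu)$.

We now use a one-sided version of the selection of senior vertices in \cite[Section 6]{JN}. Call $P\in\D$ \emph{senior} if $g(P)>0$ and $g(P)\geq2^{-\gamma k}g(P^{(k)})$ for all $k\geq0$. If $e(Q)>0$, let $Q^*$ be a cube $Q^{(k)}$ at which the maximum in (\ref{ancestor}) is attained. Then $Q^*$ is senior. Also, by (\ref{ancestor}),
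\begin{equation}\label{seniorbound}
e(P)\leq Cg(P)\quad\text{for every senior cube }P.
\end{equation}

\begin{lem}\label{count}
For every $\lambda>0$, there are at most $C\lambda^{-3/2}\|f\|^2$ senior cubes $P$ with $g(P)>\lambda$.
\end{lem}

\begin{proof}
It is enough to count those with $\lambda<g(P)\leq2\lambda$. For such a cube, (\ref{massenergy}) and (\ref{seniorbound}) give $\mu(3P)\leq C_1\lambda^{1/2}\ell(P)^{2s/3}$. Thus the set where $2C_1f\leq\lambda^{1/2}\ell(P)^{-s/3}$ contributes at most $\tfrac\lambda2$ to $g(P)$. It follows that
$$1\leq\frac2\lambda\int_{3P}\ell(P)^{-s/3}\,\chi_{\{\ell(P)^{-s/3}<2C_1\lambda^{-1/2}f\}}\,f\,d\mu.$$
Now sum over $P$. Each point lies in at most $3^d$ cubes $3P$ of a given size, and the sum over the sizes is geometric. The total is at most $C\lambda^{-3/2}\int f^2d\mu$.
\end{proof}

In particular, $g(P)\leq C\|f\|^{4/3}$ for every senior cube. Since $r>\tfrac32$, the lemma yields
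\begin{equation}\label{seniorsum}
\sum_{P\text{ senior}}g(P)^r\leq C\|f\|^{4r/3}.
\end{equation}

Fix a senior cube $P$ and $k\geq0$. The cubes $3Q$ with $Q^{(k)}=P$ lie in $3P$ and have bounded overlap, so $\sum_{Q:\,Q^{(k)}=P}e(Q)\leq C2^{kj_0}e(P)$. Together with (\ref{ancestor}) and (\ref{seniorbound}), this gives
$$\sum_{Q:\,Q^*=Q^{(k)}=P}e(Q)^r\leq C\bigl(2^{-\gamma k}g(P)\bigr)^{r-1}\,2^{kj_0}g(P).$$
By (\ref{gamma}), the sum of the right hand side over $k$ is at most $Cg(P)^r$. Summing over $P$ and using (\ref{seniorsum}) completes the proof of Theorem \ref{wolffthm}.

\begin{rem}\label{thin}
Let $0\leq\sigma<\tfrac{s-3}4$. Suppose that a family $\mathcal{F}\subset\D$ contains at most $A2^{k\sigma}$ descendants of generation $k$ of any dyadic cube, for every $k\geq0$. Then
$$\sup_{\lambda>0}\ \lambda\,\#\{Q\in\mathcal{F}:w_\mu(Q)>\lambda\}\leq CA\liminf_{\eps\to0}\int|\RR_\eps\mu|^2d\mu.$$
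To see this, run the argument above with $\gamma\in(\tfrac{2\sigma}3,\tfrac{s-3}6)$. If $w_\mu(Q)>\lambda$ and $Q^*=Q^{(k)}$, then $g(Q^*)>c2^{\gamma k}\lambda^{2/3}$. By Lemma \ref{count}, the number of such cubes $Q\in\mathcal{F}$ is at most $CA2^{k(\sigma-3\gamma/2)}\lambda^{-1}\|f\|^2$, which is summable in $k$.
\end{rem}

\section{The proof of Proposition \ref{noconc}}\label{concsec}

Suppose that the energy in a ball comes mostly from pairs of points that are very close together. Then the equilibrium equation yields a monotonicity formula of the kind familiar for stationary varifolds \cite{All}, with exponent $s-1$. The error in this formula at scale $r$ is essentially the energy of the pairs at distance about $r$. Summed over all scales, the errors are thus bounded by the total energy. So the formula holds, up to a bounded factor, at most pairs.

In this section and the next, constants may also depend on $\mu$. Fix a large $R$, and write
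$$\nu=\mu_R,\qquad D=\frac{\M_\mu(R)}{R^s},\qquad d\pi(x,y)=\frac{d\nu(x)\,d\nu(y)}{|x-y|^{s-1}},\qquad\tau(A)=\pi(A\times\R^d).$$
Note that $\nu(\R^d)\leq CDR^s$ and $D\geq cR^{-s}$.

\subsection{The choice of a ball}
Let $N=\lceil(2s+2)\log_2R\rceil$, and let $B_i=B(0,(1+\tfrac iN)R)$ for $0\leq i\leq N$. By (\ref{growth}), the products $\nu(B_i)\tau(B_i)$ lie between $c$ and $CR^{2s+1}$. If $R$ is large, they cannot double at every step. So there are consecutive balls $B=B_i$ and $B'=B_{i+1}$ with
$$\nu(B')\leq2M,\qquad\tau(B')\leq2T,\qquad\text{where }M=\nu(B),\ T=\tau(B).$$
Put $\rho=\tfrac R{2N}$, so that $B(z,2\rho)\subset B'$ for $z\in B$.

Let $\zeta$ be a function supported in $B'$, with $0\leq\zeta\leq1$, $\zeta=1$ on $B$, and $\|\zeta\|_{\Lip}\leq1/\rho$. Testing (\ref{equil}) with $\zeta$ times a unit vector gives $|\int\zeta H\,d\nu|\leq\tau(B')/\rho$. By (\ref{Hlip}), the oscillation of $H$ is at most $CD$. Therefore
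\begin{equation}\label{Hsup}
\|H\|_\infty:=\sup_{B(0,4R)}|H|\leq\frac{2T}{\rho M}+CD.
\end{equation}
We shall prove that
\begin{equation}\label{goal}
T\leq CN^{s+1}MDR.
\end{equation}
This gives (\ref{noconc1}), because $\E_\mu(B(0,R))\leq T$ and $M\leq CDR^s$. Combined with (\ref{Hsup}), it also gives (\ref{noconc2}). In proving (\ref{goal}) we may assume that $T\geq MDR$. Then (\ref{Hsup}) becomes
\begin{equation}\label{Hsup2}
\rho M\|H\|_\infty\leq CT.
\end{equation}

\subsection{A monotonicity formula}
Let $\varphi_r(x)=(1-|x|^2/r^2)_+^3$ and $\eta(u)=\min(u,1/u)$. Define
$$F(z,r)=\iint\varphi_r(x-z)\,\varphi_r(x-y)\,d\pi(x,y),$$
and define a measure $\eps_r$ by
$$\eps_r(A)=r\|H\|_\infty\nu(A)+\iint_{A\times\R^d}\eta\Bigl(\frac{|x-y|}r\Bigr)d\pi(x,y).$$
Since $\int_0^\infty\eta(u)\tfrac{du}u=2$, inequality (\ref{Hsup2}) gives
\begin{equation}\label{errors}
\int_0^\rho\eps_r(B')\,\frac{dr}r\leq CT.
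\end{equation}

\begin{lem}\label{mono}
For $z\in B$ and $0<r\leq\rho$,
$$r\,\partial_rF(z,r)\geq(s-1)F(z,r)-C\eps_r(B(z,r)).$$
\end{lem}

\begin{proof}
Consider the vector fields
$$v(x)=\varphi_r(x-z)(x-z),\qquad a(x)=\sqrt6\,\Bigl(1-\frac{|x-z|^2}{r^2}\Bigr)_+\frac{x-z}r.$$
They satisfy
$$\nabla v(x)=\varphi_r(x-z)I-a(x)\otimes a(x),\qquad r\,\partial_r\varphi_r(x-z)=|a(x)|^2.$$
Both $\varphi_r$ and $a$ are bounded by $C$ and have Lipschitz constant at most $C/r$. With $e=\tfrac{x-y}{|x-y|}$, put
$$\psi(x)=\varphi_r(x-z)-\frac{|a(x)|^2}{s-1},\qquad P(x,y)=\frac{a(x)\cdot a(y)}{s-1}-(a(x)\cdot e)(a(y)\cdot e).$$
We claim that
\begin{equation}\label{taylor}
\Bigl||x-y|^{s-1}\Gamma_v(x,y)-\varphi_r(x-y)\psi(x)-P(x,y)\Bigr|\leq C\eta\Bigl(\frac{|x-y|}r\Bigr).
\end{equation}
If $|x-y|\leq r$, then the first term, and also the sum $\varphi_r(x-y)\psi(x)+P(x,y)$, differ from $\varphi_r(x-z)-(a(x)\cdot e)^2$ by at most $C|x-y|/r$. If $|x-y|>r$, then the first term is at most $2r/|x-y|$ in absolute value, the second is zero, and the third is bounded and vanishes for $|x-y|>2r$. This proves (\ref{taylor}). Its left hand side is zero unless $x$ or $y$ lies in $B(z,r)$.

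Next, $\iint P\,d\pi\geq0$. Indeed, for $u\in\R^d\setminus\{0\}$,
$$\frac1{|u|^{s-1}}\Bigl(I-(s-1)\frac{u\otimes u}{|u|^2}\Bigr)=\frac1{\Gamma(p)}\int_0^\infty(I-2\alpha\,u\otimes u)\,e^{-\alpha|u|^2}\alpha^{p-1}d\alpha.$$
For each $\alpha$, the integrand is a positive multiple of $-\nabla^2e^{-\alpha|u|^2}$, whose Fourier transform is a non-negative matrix. Fubini's theorem applies because $\nu$ has finite energy.

Now integrate (\ref{taylor}) against the symmetric measure $\pi$. By (\ref{equil}), we have $\iint\Gamma_v\,d\nu\,d\nu\leq2r\|H\|_\infty\nu(B(z,r))$. Hence
$$F(z,r)-\frac1{s-1}\iint|a(x)|^2\varphi_r(x-y)\,d\pi(x,y)\leq C\eps_r(B(z,r)).$$
The double integral is at most $r\,\partial_rF(z,r)$, since $\varphi_r(x-y)$ increases with $r$.
\end{proof}

\subsection{Good pairs}
From the definition of $F$,
\begin{equation}\label{Flower}
F(z,r)\geq c\,\pi\bigl(\{(x,y):|x-z|\leq\tfrac r2,\ |x-y|\leq\tfrac r2\}\bigr)\geq c\,\frac{\nu(B(z,\tfrac r4))^2}{r^{s-1}}.
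\end{equation}
In particular, $F(z,r)>0$ for $z\in\supp\nu$. For $z\in B\cap\supp\nu$ and $0<|z-z'|\leq\tfrac\rho8$, define
$$Z(z,z')=\int_{8|z-z'|}^\rho\frac{\eps_r(B(z,r))}{F(z,r)}\,\frac{dr}r.$$
For all other pairs, put $Z=0$.

Any ball $B(x,r)$ can be split into at most $C$ sets of diameter less than $\tfrac r2$. Applying the first inequality of (\ref{Flower}) on each of them, we get
$$\iint_{\{z\in B(x,r),\ |z-z'|\leq r/8\}}\frac{d\pi(z,z')}{F(z,r)}\leq C.$$
Integrate this with respect to $d\eps_r(x)\tfrac{dr}r$ over $B'\times(0,\rho)$. By (\ref{errors}), the outcome is $\iint Z\,d\pi\leq C_2T$. Call a pair $(z,z')$ with $z\in B\cap\supp\nu$ \emph{good} if $Z(z,z')\leq2C_2$. By Chebyshev's inequality, the good pairs have $\pi$-measure at least $\tfrac T2$.

Let $(z,z')$ be a good pair with $\ell=|z-z'|\in(0,\tfrac\rho8]$. Divide the inequality of Lemma \ref{mono} by $rF(z,r)$, and integrate from $8\ell$ to $\rho$. Since $F(z,\rho)\leq\tau(B')\leq2T$, we obtain $F(z,8\ell)\leq C(\ell/\rho)^{s-1}T$. By (\ref{Flower}), this means that
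\begin{equation}\label{gooddensity}
\nu(B(z,2\ell))\leq C\,(T\rho^{1-s})^{1/2}\,\ell^{s-1}.
\end{equation}

Fix $z\in B\cap\supp\nu$. We estimate the integral of $|z-z'|^{1-s}d\nu(z')$ over those $z'$ for which $(z,z')$ is good, in three ranges.
\begin{itemize}
\item The range $|z-z'|<R^{-s}$ contributes at most $CR^{-s}\leq CDR$, by (\ref{growth}).
\item The range $|z-z'|>\tfrac\rho8$ contributes at most $C\rho^{1-s}\nu(\R^d)\leq CN^{s-1}DR$.
\item The remaining range is covered by at most $CN$ annuli of the form $2^{k-1}\leq|z-z'|<2^k$. If such an annulus contains a point $z'$ of this range with $(z,z')$ good, then the annulus lies in $B(z,2|z-z'|)$. By (\ref{gooddensity}), it contributes at most $C(T\rho^{1-s})^{1/2}$.
\end{itemize}
Integrating over $z\in B$ gives
$$\frac T2\leq CN^{s-1}MDR+CNM(T\rho^{1-s})^{1/2}.$$
Thus $T\leq CN^{s-1}MDR+CN^2M^2\rho^{1-s}$. Since $M\leq CDR^s$ and $\rho=\tfrac R{2N}$, this proves (\ref{goal}), and with it Proposition \ref{noconc}.

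\section{Growth at infinity}\label{infinity}

We can now prove Theorem \ref{growththm}. Observe that
$$\min\Bigl(s-1,\frac{3s-1}4\Bigr)=\frac{s-1+\kappa}2.$$
So we may fix $j\in(1,\kappa)$ for which $b'=\tfrac{s-1+j}2$ exceeds $b$. Note that $b'>1$. For large $R$, set
$$S=\iint\frac{d\mu_R(x)\,d\mu_R(y)}{\max(\langle x\rangle,\langle y\rangle)^j\,|x-y|^{s-1}},\qquad A=(\log R)^{s+2}\,\frac{\M_\mu(R)}{R^{b'}}.$$
Then $c\leq S<\infty$, with $c$ independent of $R$. Also
\begin{equation}\label{massS}
\mu(B(0,r))\leq CS^{1/2}r^{b'}\quad\text{for }1\leq r\leq8R.
\end{equation}

Using a cutoff at scale $R$, split the field $x/\langle x\rangle^j$ as $v_1+v_2$, where
$$v_1\in\Lip_0(B(0,2R)),\qquad|v_1(x)|\leq\langle x\rangle^{1-j},\qquad\|v_2\|_{\Lip}\leq CR^{-j}.$$
Since $b'+1-j=s-b'>0$, we deduce from (\ref{equil}), (\ref{massS}) and (\ref{noconc2}) that
$$|\langle\RR\mu_R,v_1\rangle|\leq\|H\|_\infty\int_{B(0,2R)}\langle x\rangle^{1-j}d\mu\leq C\|H\|_\infty S^{1/2}R^{s-b'}\leq CAS^{1/2}.$$
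For the other piece, apply (\ref{noconc1}) with $8R$ in place of $R$, and use $\M_\mu(8R)\leq8^{s+1}\M_\mu(R)$. This gives
$$|\langle\RR\mu_R,v_2\rangle|\leq CR^{-j}\E_\mu(B(0,8R))\leq CA^2.$$
Proposition \ref{virial}, applied to $\mu_R$, now yields $S\leq CAS^{1/2}+CA^2$. Hence $A\geq cS^{1/2}\geq c$. In other words,
\begin{equation}\label{final}
\M_\mu(R)\geq c\,\frac{R^{b'}}{(\log R)^{s+2}},
\end{equation}
which exceeds $R^b$ for large $R$.

For the last assertion of the theorem, suppose that $\mu(B(0,r))<r^b$ for all $r\in[R,R^s]$. Using (\ref{growth}) for the radii larger than $R^s$, we get
$$\M_\mu(R)\leq C\sum_{k\geq0}2^{-k(s+1)}\mu(B(0,2^kR))\leq CR^b+CR.$$
For large $R$ this contradicts (\ref{final}). Theorem \ref{growththm} is proved.

\medskip

In Section \ref{senior} each cube was tested with a radial field of its own. The appendix shows that, in high dimensions, these fields cannot be made to decay much faster. Lowering $q$ below $2$ therefore seems to call for fields adapted to many cubes at once.

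\begin{ques}
Does Theorem \ref{wolffthm} hold for every $q>1$, for all $s$ and $d$?
\end{ques}

\appendix

\section{The range of exponents in Proposition \ref{virial}}\label{sharp}

Fix $\theta>\tfrac12$, and let $j=\theta s$ and $v(x)=x/\langle x\rangle^j$. We show that if $s$ is large, and $d$ is large in terms of $s$, then $\langle\RR\mu,v\rangle<0$ for some finite measure $\mu$ of finite energy.

The measure will have compact support away from the origin. By dilating it, we may therefore replace $\langle x\rangle$ by $|x|$. Then (\ref{cylinder}) holds with $X=x$ and $Y=y$. Choose $\eta>0$ and $t>0$ so small that
$$\Bigl(1-\frac{\tanh t}{1-\eta}\Bigr)^{-1/2}<e^{\theta t},$$
and that $\omega_0=\cosh^2t-\delta_0$ lies in $(\tfrac12,1)$, where $\delta_0=(1-\eta)\sinh t\cosh t$. Let
$$\Sigma=\bigl\{x\in\R^d:|x|=1,\ x_1=\sqrt{2\omega_0-1}\bigr\}.$$
Define $\mu$ by requiring that $|x|^{-p-j/2}d\mu(x)$ be the sum of the uniform probability measures on the spheres $\Sigma$ and $e^{2t}\Sigma$.

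Let $d\to\infty$ with $s$ fixed. The distance between two independent uniform points of a unit sphere tends to $\sqrt2$ in probability, and each of its negative moments stays bounded. Thus $\omega\to\omega_0$ in probability, and $4^p\langle\RR\mu,v\rangle$ tends to
$$k_j(0,\omega_0)+k_j(t,\omega_0)=\delta_0^{-p}\Bigl[\Bigl(1-\frac{\tanh t}{1-\eta}\Bigr)^{-p}+\cosh jt-\frac{\sinh jt}{1-\eta}\Bigr].$$
As $s\to\infty$, the first term in the bracket is $o(e^{jt})$, while the other two add up to $-\bigl(\tfrac{\eta}{2(1-\eta)}+o(1)\bigr)e^{jt}$. So the limit is negative for large $s$.

\end{document}
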